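\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\F{{\mathbb F}}
\def\calA{\mathscr{A}}
\def\calB{\mathscr{B}}
\def\calH{\mathscr{H}}
\def\calN{\mathscr{N}}
\def\calP{\mathscr{P}}
\def\Diff{\mathrm{Diff}}
\def\Emb{\mathrm{Emb}}
\def\fEmb{\Emb^{\mathrm{fr}}}
\def\tEmb{\Emb^{\mathrm{tw}}}
\def\Map{\mathrm{Map}}
\def\Aut{\mathrm{Aut}}
\def\GC{\mathsf{GC}}
\def\Int{\mathrm{Int}\,}
\def\bC{\overline{C}}
\def\ve{\varepsilon}

\title[Homotopy groups of spheres and $\Diff(S^4)$]{Homotopy groups of spheres as summands of the homotopy groups of $\Diff(S^4)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

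\begin{document}

\begin{abstract}
We prove that $\Omega^6(S^7\vee S^{23})$ is a retract of $\Diff(S^4)$ after inverting finitely many primes, and we prove a corresponding statement for $B\Diff(D^d,\partial)$ in each even dimension $d\geq 4$. Hence, away from these primes, every stable homotopy group of spheres and every finite abelian group is a direct summand of infinitely many homotopy groups of $\Diff(S^4)$. The geometric input is that Watanabe's graph surgery classes commute with the classes in the homotopy of $PL(d)$ which act trivially on the little disks operad.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{\bf Introduction}

Here is our main result. For the 4-dimensional Smale conjecture and its disproof, see \cite{Wa18,Wa21}.

\begin{Thm}[Theorem~\ref{thm:retract}]\label{thm:main}
Suppose that $d\geq 4$ is even, and put $W=S^{3d-5}\vee S^{11d-21}$. There are an even integer $N>0$ and maps
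\[ \Omega^{d+1}W\longrightarrow B\Diff(D^d,\partial)\longrightarrow \Omega^{d+1}W \]
whose composition becomes a homotopy equivalence after inverting $N$.
\end{Thm}

We spell out what this means for $d=4$. Let $\pi_k^s$ denote the $k$-th stable homotopy group of spheres.

\begin{Cor}\label{cor:main}
There is an integer $N>0$ with the following properties.
\begin{enumerate}
\item For each $n\geq 1$, the group $\pi_{n+6}(S^7\vee S^{23})[\frac1N]$ is a direct summand of $\pi_n(\Diff(S^4))[\frac1N]$.
\item Fix $k\geq 0$. For all large $n$ with $n-k$ odd, $\pi_n(\Diff(S^4))[\frac1N]$ has a direct summand which is a sum of exponentially many (in $n$) copies of $\pi_k^s[\frac1N]$.
\item Every finite abelian group of order prime to $N$ is a direct summand of $\pi_n(\Diff(S^4))$ for all large even $n$.
\end{enumerate}
\end{Cor}
\begin{proof}
The splitting $\Diff(S^4)\simeq O_5\times\Diff(D^4,\partial)$ gives (1). By Hilton's theorem \cite{Hi}, $\pi_*(S^7\vee S^{23})$ has a summand $\pi_*(S^{m+1})$ for each basic product of degree $m$ in two generators of degrees $6$ and $22$. The number of these grows exponentially along the even integers $m$. Taking $m=n+5-k$ gives (2). For an odd prime $p$, each $\Z/p^r$ is a summand of some $\pi_k^s$ with $k$ odd, in the image of $J$. The composition in Theorem~\ref{thm:main} is bijective on the torsion of order prime to $N$, so that this torsion splits off without localizing. This gives (3).
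\end{proof}

\begin{Rem}
Theorem~\ref{thm:main} is a lower bound, and we do not determine the homotopy type of $\Diff(S^4)$. The proof does not give a value of $N$, and says nothing at the prime $2$. It uses published computer calculations of graph cohomology in loop orders at most $10$, which are listed in Theorem~\ref{thm:GC}(3).
\end{Rem}

The method is as follows. We regard Watanabe's classes as rational homotopy classes of the group $PL(d)$, where they have Samelson products. We take the classes $\alpha$ and $\beta$ of the trivalent graphs with $3$ and $6$ loops, and the class $\ve$ of the tangent bundle of $S^d$. A Toda bracket of $\ve$, $\ve$ and $[\alpha,\beta]$ is a new class $\gamma$. The two spheres of $W$ are $\alpha$ and $\gamma$. To construct the retraction, we send a homeomorphism of $\R^d$ fixing two points to the image of the segment between them. This takes $\alpha$ and $\gamma$ to the elements $\sigma_3$ and $\{\sigma_3,\{\sigma_3,\sigma_5\}\}$ of the Grothendieck--Teichm\"uller Lie algebra. We show that these generate a free Lie algebra modulo almost every prime.

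The difficulty is to show that the Toda bracket is defined. This is a \emph{vanishing} statement about $\pi_*(B\Diff(D^4,\partial))\otimes\Q$, so characteristic classes cannot prove it. It follows from Theorem~\ref{thm:central}, which is the main geometric result of the paper.

\subsection{Contents of the paper}
The proof has three parts.
\begin{enumerate}
\item[(i)] The action of $PL(d)$ on the little disks operad, and its description by graphs. This is recalled in \S\ref{s:operad}. Its relation to Kontsevich's characteristic classes is proved in Appendix~\ref{s:kon}.
\item[(ii)] The construction of $\gamma$ in \S\ref{s:toda}. It rests on Theorem~\ref{thm:central}, whose proof is postponed to \S\ref{s:central}.
\item[(iii)] The construction of the retraction in \S\ref{s:computation}.
\end{enumerate}
On a first reading, \S\ref{s:operad}--\ref{s:computation} are enough to see how the theorem is obtained.

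\subsection{What is different from earlier work}
Watanabe \cite{Wa18,Wa21} proved that $\pi_{(d-3)k}(B\Diff(D^d,\partial))\otimes\R$ surjects onto the space $\calA_k\otimes\R$ of trivalent graphs. Botvinnik and Watanabe \cite{BW2} treat graphs of higher valence when $d$ is large. Kupers--Randal-Williams \cite{KRW} and Krannich--Randal-Williams \cite{KrRW} compute the rational homotopy groups in ranges of degrees for high-dimensional disks. These results are rational. In dimension $4$, Kang, Park and Taniguchi \cite{KPT} recently found an exotic diffeomorphism of $S^4$ by Seiberg--Witten theory. Theorem~\ref{thm:main} splits off a whole space, together with all its torsion away from $N$.

We construct no surgery for vertices of higher valence. Instead we make one differential in the spectral sequence of Khoroshkin--Willwacher--\v{Z}ivkovi\'c \cite{KWZ} act on actual bundles. That this spectral sequence comes from the rotation group is due to Khoroshkin and Willwacher \cite{KW}. Several other ideas are borrowed. Descriptions of graph surgery by families of circles are in \cite{BW1}; see also \cite{Ga}. The principle that 1-dimensional data only see the little disks operad underlies the work of Krannich and Kupers \cite{KK1}. The space $\calN$ of \S\ref{s:central} is modelled on Williams' shift equivalence, and the use of cyclic covers there resembles arguments in \cite{BG}. The image of a segment is the invariant by which Drinfeld \cite{Dr} and Ihara \cite{Ih} describe automorphisms when $d=2$. Over $\Q$, the freeness in Lemma~\ref{lem:free} is a special case of Brown's theorem \cite{Br}.

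\subsection{Notations and conventions}
\begin{enumerate}
\item[(a)] The integer $d\geq 4$ is even, and $q=d-2$.
\item[(b)] $G$ is the simplicial group of orientation preserving PL homeomorphisms of $\R^d$. It is connected. Brackets in $\pi_*(G)$ are Samelson products.
\item[(c)] We write $\pi_n^\Q(X)=\pi_n(X)\otimes\Q$. We often use that $\pi_n(SO_d)$ is finite for $n>2d-5$.
\item[(d)] A \emph{handlebody} is the interior of an oriented $d$-manifold made of one 0-handle and finitely many 1-handles.
\item[(e)] $\calA_k$ is the space $\calA_k^{\mathrm{even}}$ of \cite{Wa21}, spanned by trivalent graphs with $2k$ vertices modulo the IHX relation. The homomorphism $Z_k\colon\pi_{(d-3)k}(B\Diff(D^d,\partial))\to\calA_k\otimes\R$ is Kontsevich's characteristic class.
\item[(f)] $L$ is the free Lie ring on $x,y$, both of degree $q$. For $f\in L$, the derivation $D_f$ is given by $D_f(x)=0$ and $D_f(y)=[y,f]$. The Ihara bracket is
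\[ \{f,g\}=D_f(g)-D_g(f)+[f,g], \]
so that $[D_f,D_g]=D_{\{f,g\}}$.
\end{enumerate}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{\bf The action of $PL(d)$ on the little disks operad}\label{s:operad}

This section fixes the setting and states the known results that we use.

\subsection{Framed manifolds}\label{ss:framed}
A \emph{framing} of an oriented PL $d$-manifold $M$ without boundary is a null-homotopy of the map $M\to BG$ which classifies its tangent microbundle. A \emph{framed embedding} is an open embedding together with a homotopy between the two framings on its source. Framed manifolds and the spaces $\fEmb(M,M')$ of framed embeddings form an $\infty$-category. It is the fiber of a family of $\infty$-categories over $BG$, and hence $G$ acts on it. We write $M^g$ for $M$ with its framing changed by the constant $g\in G$.

Smoothing theory for PL manifolds holds in every dimension, including $4$ (\cite{BL}). It identifies this $\infty$-category with that of smooth framed manifolds, and it gives Morlet's equivalence
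\begin{equation}\label{eq:morlet}
B\Diff(D^d,\partial)\simeq\Omega^d_0(G/SO_d).
\end{equation}
Thus we may construct framed manifolds and embeddings smoothly. By immersion theory and general position, each homotopy class of maps from a framed handlebody to a framed manifold contains exactly one isotopy class of framed embeddings.

A \emph{twisted embedding} from $M$ to $M'$ is an element $g\in G$, its \emph{twist}, together with a framed embedding $M^g\to M'$. Twisted embeddings can be composed, and there is a fiber sequence
\[ \fEmb(M,M')\to\tEmb(M,M')\to G. \]
In particular $\tEmb(\R^d,\R^d)\simeq G$.

Let $\calB(M)$ be the component of $M$ in the classifying space of framed manifolds which are identified with $M$ outside a compact set. Forgetting the framing gives a map $\calB(M)\to B\Diff_c(M)$, whose fiber is a union of components of $\Map_c(M,SO_d)$. The Alexander trick gives $\calB(\R^d)\simeq\Omega_0^dG$. Using this we identify
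\[ \pi_{m+d}^\Q(G)=\pi_m^\Q(\calB(\R^d))=\pi_m^\Q(B\Diff(D^d,\partial))\qquad(m\geq d-3). \]
The action of $g$ identifies $\calB(M)$ with $\calB(M^g)$. So a twisted embedding induces a based map $\calB(M)\to\calB(M')$, by cutting and pasting. A class $\theta\in\pi_j(\tEmb(M,M'))$ and a class $\xi\in\pi_m(\calB(M))$ give a map $S^j\to\Omega^m\calB(M')$. Translating it to the component of the constant map, we obtain
\[ \langle\theta,\xi\rangle\in\pi_{j+m}(\calB(M')). \]
This pairing is bilinear and depends only on the free homotopy class of $\theta$.

\begin{Lem}\label{lem:samelson}
If $M=M'=\R^d$, $z\in\pi_j^\Q(G)$ and $j\geq d$, then $\langle z,\xi\rangle=\pm[z,\xi]$ in $\pi^\Q_*(G)$.
\end{Lem}
\begin{proof}
The derivative of $g\in G$ is canonically homotopic to the constant $g$. Hence $g$ takes $\varphi\in\Map_c(\R^d,G)$ to $g\,(\varphi\circ g^{-1})\,g^{-1}$. The conjugation contributes the Samelson product. The precomposition contributes torsion, because $\pi_j(\Omega^dS^d)$ is finite.
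\end{proof}

\subsection{Graph complex}
The endomorphism operad of the framed manifold $\R^d$ is the little disks operad $E_d$. So $G$ acts on $E_d$. On $E_d(n)$, which is equivalent to the configuration space $C_n(\R^d)$, this is the usual action. Let $A_r$ be the space of derived automorphisms of the truncation of $E_d$ to arities $\leq r$.

Let $\GC^2_d$ be Kontsevich's dg Lie algebra of connected graphs with valences at least $2$, whose differential $\delta$ splits vertices. A graph with $\ell$ loops and $2\ell+i$ edges has homological degree $q\ell-i$. We denote by $\calH^{\ell,i}$ the part of the homology $H(\GC_d^2)$ represented by such graphs. It does not depend on the even integer $d$.

\begin{Thm}[{Fresse--Turchin--Willwacher \cite{FTW}, \cite[Theorem~A]{FW}}]\label{thm:FW}\mbox{}
\begin{enumerate}
\item The monoid $\Aut(E_d^\Q)$ is equivalent to the semidirect product of $\Q^\times$ with the simplicial group associated to $\GC^2_d$, where $t\in\Q^\times$ acts on graphs with $\ell$ loops by $t^\ell$. Thus the positive truncation of $\GC^2_d$ is a Quillen model for the classifying space of the identity component.
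\item For $j\geq 2$, rationalization identifies $\pi_j^\Q(A_r)$ with $\pi_j$ of the automorphism space of the $r$-truncation of $E_d^\Q$ (see also \cite[\S7]{KK1}).
\end{enumerate}
\end{Thm}

We obtain a homomorphism of graded Lie algebras
\[ \rho\colon\pi_*^\Q(G)\to H(\GC_d^2), \]
which preserves Lie--Massey products. By (2), if $z\in\pi_j(G)$, $j\geq2$ and $\rho(z)=0$, then for each $r$ some nonzero multiple of $z$ vanishes in $\pi_j(A_r)$.

The quotient of the Lie algebra $\pi_*^\Q(\Omega C_3(\R^d))$ by its center is $L\otimes\Q$. The rational homotopy of $C_3(\R^d)$ lies in odd degrees. So a class of even degree in $\pi_*(\Aut(E_d^\Q))$ lifts to the based self-equivalences of $C_3(\R^d)_\Q$. It then induces a derivation of $L\otimes \Q$, well-defined modulo inner derivations, which we call its \emph{outer derivation}.

\begin{Thm}\label{thm:GC}\mbox{}
\begin{enumerate}
\item (\cite{Wi15}) The homology with one loop has a basis of polygons $O_{4j+1}$, $j\geq0$, of degrees $d-1-4j$. For $\ell\geq2$, we have $\calH^{\ell,i}=0$ unless $0\leq i\leq\ell-3$, and $\calH^{\ell,\ell-3}\cong\calA_{\ell-1}$. The latter is spanned by graphs without bridges (see also \cite{CGV}).
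\item (\cite[Theorems~1.1, 1.2]{Wi15}) The Lie algebra $\bigoplus_\ell\calH^{\ell,0}$ is isomorphic to the graded Lie algebra $\mathfrak{grt}_1\subset(L\otimes\Q,\{\,,\})$, in such a way that the outer derivation of $f\in\mathfrak{grt}_1$ is $D_f$. For $\ell=3,5$ there is $\sigma_\ell\in\mathfrak{grt}_1$ of length $\ell$ which equals $\mathrm{ad}_x^{\ell-1}(y)$ modulo words with at least two letters $y$ (\cite{Dr}).
\item (\cite{BNM,BrW}, \cite[Tables~1, 2]{Wi25}) For $2\leq\ell\leq7$, the nonzero groups are $\calH^{3,0}$, $\calH^{5,0}$, $\calH^{7,0}$ and $\calH^{6,3}$. These and $\calH^{8,0}$ are one dimensional. Moreover, $\calH^{10,1}=0$.
\item (\cite[\S3]{KWZ}) The operator $\nabla=[O_1,-]$ adds an edge in all ways. The loop order filtration for $\delta+\nabla$ gives a spectral sequence converging to $0$, whose first page is $H(\GC^2_d)$ with the class $O_1$ omitted. Its $r$-th differential adds $r$ loops and one edge.
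\end{enumerate}
\end{Thm}

The statement on derivations in (2) is usually given for $d=2$; see also the introduction of \cite{FW}. The equivalence of Theorem~\ref{thm:FW} comes from the action of $\GC_d^2$ on Kontsevich's graph model of $E_d$. For even $d$, this action differs from the one for $d=2$ only by an even regrading.

Finally, we need to know that $\rho$ sees the classes which Kontsevich's integrals see.

\begin{Prop}[Proof in Appendix~\ref{s:kon}]\label{prop:kon}
If $z\in\pi^\Q_{(d-3)k+d}(G)$ and $\rho(z)=0$, then $Z_k(z)=0$.
\end{Prop}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{\bf A Toda bracket of graph surgery classes}\label{s:toda}

\begin{Thm}[Proof in \S\ref{s:central}]\label{thm:central}
Let $\Gamma$ be a connected trivalent graph with $2k$ vertices which has no self-loops, multiple edges or bridges. Graph surgery gives a class $\alpha_\Gamma\in\pi^\Q_{(d-3)k+d}(G)$ such that $Z_k(\alpha_\Gamma)=[\Gamma]$ and
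\[ [z,\alpha_\Gamma]=0 \]
for every $z\in\pi_j^\Q(G)$ with $j\geq 2d$ and $\rho(z)=0$.
\end{Thm}

Let $\alpha\in\pi_{3q}^\Q(G)$ be the class of the complete graph $K_4$. Let $\beta\in\pi^\Q_{6q-3}(G)$ be the class of a graph without bridges which generates $\calA_5$. Let $\ve\in\pi^\Q_{d-1}(G)$ be the clutching class of $TS^d$.

\begin{Lem}\label{lem:images}
The classes $\rho(\ve)$, $\rho(\alpha)$, $\rho(\beta)$ generate $\Q\,O_1$, $\calH^{3,0}$, $\calH^{6,3}$, respectively.
\end{Lem}
\begin{proof}
The orbit map to $E_d(2)\simeq S^{d-1}$ has degree $\pm2$ on $\ve$, so $\rho(\ve)\neq0$. The other two classes are nonzero by Proposition~\ref{prop:kon}. It remains to see that $H(\GC_d^2)$ contains nothing else in these degrees. By Theorem~\ref{thm:GC}(1), a class with $\ell\geq2$ loops has $\ell\geq3$ and degree at least $(q-1)\ell+3$, and polygons have degree at most $d-1<3q$. This settles the degrees $d-1$ and $3q$. In degree $6q-3$ it forces $\ell\leq6$ with $i$ odd, and Theorem~\ref{thm:GC}(3) applies.
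\end{proof}

\begin{Prop}\label{prop:gamma}
There is $\gamma\in\pi_{11q}^\Q(G)$ such that the outer derivation of $\rho(\gamma)$ is $D_\psi$, where $\psi=\{\sigma_3,\{\sigma_3,\sigma_5\}\}$.
\end{Prop}
\begin{proof}
We have $\rho[\ve,\alpha]\in\calH^{4,-1}=0$ and $\rho[\ve,\beta]\in\calH^{7,2}=0$. The degrees of $[\ve,\alpha]$ and $[\ve,\beta]$ are at least $4d-7>2d$. Hence Theorem~\ref{thm:central} gives
\[ [\ve,[\alpha,\beta]]=[[\ve,\alpha],\beta]+[\alpha,[\ve,\beta]]=0. \]
Also $[\ve,\ve]=0$, since $\pi_*^\Q(SO_d)$ lies in odd degrees. In a Quillen model of $BG$, choose cycles $e$ and $c$ representing $\ve$ and $[\alpha,\beta]$. Choose chains $a,v$ with $\partial a=\frac12[e,e]$ and $\partial v=[e,c]$. Then $[e,v]+[a,c]$ is a cycle of degree $11q$, and we let $\gamma$ be its class. This Lie--Massey product is natural modulo brackets with $\ve$ and brackets with $[\alpha,\beta]$.

We compute the same product in $\GC_d^2$. After rescaling, $\rho(\ve)$ and $\rho(\alpha)$ are represented by $O_1$ and $K_4$. Let $b$ be a trivalent representative of $\rho(\beta)$, and choose $b'$ with $\delta b'=\nabla b$. Graphs with a repeated edge vanish, so $[O_1,O_1]=0$ and $\nabla K_4=0$ as chains. We may therefore take $a=0$ and $v=[K_4,b']$. The product is then represented by $[K_4,\nabla b']$.

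The cycle $\nabla b'$ represents the second differential of $b$ in Theorem~\ref{thm:GC}(4). Now $b$ has $15$ edges. It is not hit, since no class has $14$ edges and fewer than $6$ loops. So it supports a nonzero differential. Its first differential lands in $\calH^{7,2}=0$, and for $r\geq3$ its $r$-th differential lands in $\calH^{6+r,4-2r}=0$. Thus $\nabla b'$ generates $\calH^{8,0}$. So does $\{\sigma_3,\sigma_5\}$, which is nonzero by (\ref{eq:35}) below. Hence $[K_4,\nabla b']$ represents a nonzero multiple of $\psi$.

The indeterminacy has no component in $\calH^{11,0}$. Indeed, such a component would come from $\nabla\calH^{10,1}=0$, or from the bracket of $\rho[\alpha,\beta]$ with a class with two loops, and there are no such classes. After rescaling $\gamma$, the component of $\rho(\gamma)$ with $11$ loops is therefore $\psi$.

The other components have trivial outer derivations. To see this, note that $t\in\Q^\times$ multiplies $x$ and $y$ by $t$. So it multiplies each derivation of degree $11q$ by $t^{11}$, whereas it multiplies a component with $\ell$ loops by $t^\ell$.
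\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{\bf Computation of the invariant}\label{s:computation}

\subsection{The image of a segment}
Fix distinct points $a,b\in\R^d$ and put $X=\R^d-\{a,b\}\simeq S^{d-1}\vee S^{d-1}$. Let $\calP$ be the space of paths from $a$ to $b$ which lie in $X$ except at their endpoints, based at the straight segment.

Let $T\subset STop(d)$ be the group of orientation preserving homeomorphisms of $\R^d$ fixing $a$ and $b$. The orientation preserving similarities act transitively on pairs of distinct points, with stabilizer $SO_{d-1}$. Hence $STop(d)/SO_d\simeq T/SO_{d-1}$. Since $SO_{d-1}$ fixes the segment pointwise, acting on the segment defines
\[ \Phi\colon G/SO_d\to STop(d)/SO_d\simeq T/SO_{d-1}\to\calP. \]

\begin{Lem}\label{lem:P}
The space $\calP$ is weakly equivalent to a product of loop spaces of odd dimensional spheres, with finitely many factors in each dimension. The quotient of $\pi_*(\calP)$ by its torsion is $[L,L]$.
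\end{Lem}
\begin{proof}
Let $S_a$ be the space of paths which start at $a$ and otherwise lie in $X$, and define $S_b$ in the same way. The endpoint maps $S_a\to X\leftarrow S_b$ are fibrations, equivalent to the inclusions of the two wedge summands. Their pullback is $\calP$. Map this diagram to the diagram of the two factors of $S^{d-1}\times S^{d-1}$, whose homotopy pullback is contractible. Taking fibers gives $\calP\simeq\Omega F$, where $F$ is the homotopy fiber of $S^{d-1}\vee S^{d-1}\to S^{d-1}\times S^{d-1}$. By Hilton's theorem, $\Omega F$ is the product of the spaces $\Omega S^{qn+1}$ over the basic products of length $n\geq2$ in $x,y$.
\end{proof}

\begin{Lem}\label{lem:phi}
Let $\phi\colon\pi_n^\Q(G)\to L\otimes\Q$, $n\geq d$, be induced by $\Phi$. Up to signs, $\phi$ takes Samelson products of classes of even degree to Ihara brackets. Moreover, $\phi(\alpha)$ and $\phi(\gamma)$ are nonzero multiples of $\sigma_3$ and $\psi$.
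\end{Lem}
\begin{proof}
Let $T'$ be the homotopy stabilizer in $T$ of the two half-segments in $S_a\times S_b$. The homomorphisms $T'\to T\to STop(d)$ are isomorphisms on $\pi_n^\Q$ for $n\geq d$. The group $T'$ acts on the diagram $S_a\to X\leftarrow S_b$, and it preserves a basepoint in each of $S_a$ and $S_b$. We use the first one as the basepoint of $X$. A class $z\in\pi_n^\Q(T')$ then induces a derivation of $\pi_*^\Q(\Omega X)=L\otimes\Q$, and Samelson products go to commutators.

The actions of $z$ on the based spaces $S_a$ and $S_b$ are rationally trivial, since $\pi_n(\Omega^{d-1}S^{d-1})$ is finite. The generator $x$ is carried by $S_a$, so the derivation kills it. The generator $y$ is carried by $S_b$ joined to the basepoint by the segment, and $z$ changes the segment by the family of loops $\phi(z)$. So $y$ goes to $\pm[y,\phi(z)]$, and the derivation is $\pm D_{\phi(z)}$.

For $f$ of length at least $2$, the class of $D_f$ modulo inner derivations determines $f$. Indeed, if $D_f=\mathrm{ad}_c$, then $[c,x]=0$, so $c=0$; then $[y,f]=0$, so $f=0$. This proves the first assertion. As $X$ is the fiber of $C_3(\R^d)\to C_2(\R^d)$, the derivation above represents the outer derivation of $\rho(z)$. The second assertion now follows from Lemma~\ref{lem:images}, Theorem~\ref{thm:GC}(2) and Proposition~\ref{prop:gamma}.
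\end{proof}

\subsection{Freeness modulo primes}

\begin{Lem}\label{lem:free}
Let $N$ be an even integer such that $\sigma_3$ and $\sigma_5$ have coefficients in $R=\Z[\frac1N]$. The homomorphism from the free Lie algebra over $R$ on two generators to $(L\otimes R,\{\,,\})$ which sends the generators to $\sigma_3$ and $\psi$ is a split injection of graded $R$-modules.
\end{Lem}
\begin{proof}
Both modules are free of finite rank in each degree. So it suffices to prove injectivity over $\F_p$ for each prime $p\nmid N$. We work in the free associative algebra $\F_p\langle x,y\rangle$.

Let $F_m$ be the span of the words $x^iyw$ with $i\leq m$. For $f\in F_m$, define $\lambda_m(f)\in y\,\F_p\langle x,y\rangle$ by $f\equiv x^m\lambda_m(f)$ modulo $F_{m-1}$. Let $f\in F_m$ and $g\in F_n$ with $m,n\geq1$. The element $D_f(g)$ is obtained by replacing one letter $y$ of $g$ at a time with $yf-fy$. The initial power of $x$ increases only when the first $y$ is replaced with $-fy$. It follows that
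\begin{equation}\label{eq:symbol}
\{f,g\}\in F_{m+n},\qquad \lambda_{m+n}\{f,g\}=[\lambda_n(g),\lambda_m(f)].
\end{equation}

We have $\sigma_3\in F_2$ and $\lambda_2(\sigma_3)=y$. The part of $\{\sigma_3,\sigma_5\}$ with two letters $y$ is $\{f,g\}$, where $f=x^2y-2xyx+yx^2$ and $g=\mathrm{ad}_x^4(y)=x^4y-4x^3yx+\cdots$. Modulo $F_4$,
\[ D_f(g)\equiv-x^6y^2+2x^5yxy+4x^5y^2x,\qquad D_g(f)\equiv-x^6y^2+4x^5yxy+2x^5y^2x. \]
The only word of length $8$ outside $F_4$ with more than two letters $y$ is $x^5y^3$. So $\{\sigma_3,\sigma_5\}\in F_5$, and for some constant $c$,
\begin{equation}\label{eq:35}
\lambda_5\{\sigma_3,\sigma_5\}=2(y^2x-yxy)+cy^3.
\end{equation}
By (\ref{eq:symbol}), $\psi\in F_7$ and $\lambda_7(\psi)=2(2y^2xy-yxy^2-y^3x)$.

In the lexicographic order with $x>y$, the leading word of $\lambda_7(\psi)$ is $yxy^2$. A concatenation of the words $y$ and $yxy^2$ determines its factors, since each $x$ marks one block. Hence $y$ and $\lambda_7(\psi)$ generate a free associative algebra, and so they generate a free Lie algebra. By (\ref{eq:symbol}), a nonzero Lie polynomial of bidegree $(i,j)$ in $\sigma_3,\psi$ lies in $F_{2i+7j}$ and not in $F_{2i+7j-1}$. Different bidegrees with the same length $3i+11j$ have different values of $2i+7j$. This proves injectivity.
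\end{proof}

\subsection{Construction of the retraction}

\begin{Lem}\label{lem:self}
Let $Q$ be a product of spaces $\Omega S^{2n+1}$, $n\geq1$, with finitely many factors in each dimension, and let $R\subset\Q$ be a subring. If a map $f\colon Q\to Q$ is an isomorphism on $(\pi_*(Q)/\mathrm{torsion})\otimes R$, then it is an $R$-local equivalence.
\end{Lem}
\begin{proof}
The ring $H^*(Q;R)$ is the divided power algebra on the dual $V$ of $(\pi_*(Q)/\mathrm{torsion})\otimes R$. It is torsion free, so $f^*$ commutes with divided powers. Thus $f^*$ preserves the decreasing filtration by word length. Words of length at least $2$ vanish on spheres, so $f^*$ induces an automorphism on the quotient $V$ of length one. The other quotients are divided powers of $V$. Hence $f^*$ is an isomorphism, and $Q$ is simply connected and of finite type.
\end{proof}

By (\ref{eq:morlet}), Theorem~\ref{thm:main} is obtained from the next theorem by looping $d$ times.

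\begin{Thm}\label{thm:retract}
Let $W=S^{3q+1}\vee S^{11q+1}$. There are an even integer $N>0$ and maps $\Omega W\to G/SO_d\to\Omega W$ whose composition is an equivalence after inverting $N$.
\end{Thm}
\begin{proof}
Integral multiples of $\alpha$ and $\gamma$ define $W\to BG$, and hence a loop map $\Omega W\to G$. The quotient of $\pi_*(\Omega W)$ by its torsion is the free Lie ring on two generators. By Lemmas~\ref{lem:phi} and \ref{lem:free}, for a suitable $N$ the composition
\[ \Omega W\to G/SO_d\stackrel{\Phi}{\longrightarrow}\calP \]
is split injective on $(\pi_*/\mathrm{torsion})\otimes\Z[\frac1N]$. In each degree, choose a left inverse and multiply it by a power of $N$ to obtain an integer matrix. Both $\calP$ and $\Omega W$ are products of loop spaces of odd spheres. Any integer matrix is realized by a map $(\Omega S^{2n+1})^s\to(\Omega S^{2n+1})^t$, using products and powers of loops. So these matrices are realized by a map $\calP\to\Omega W$. Lemma~\ref{lem:self} applies to the resulting self-map of $\Omega W$.
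\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{\bf Self-embeddings of handlebodies: Proof of Theorem~\ref{thm:central}}\label{s:central}

\subsection{The idea}
A self-embedding of a handlebody has a closed manifold of orbits. A class $z$ with $\rho(z)=0$ acts trivially on spaces of embeddings between handlebodies, and hence on the resulting families of closed manifolds. We show that graph surgery gives such a family when the graph is placed in $T^2\times S^{d-2}$ so that each edge winds $n$ times around the first circle, for any $n\geq1$. The action of $z$ turns out to be polynomial in $n$. Its value at $n=0$ is the Samelson product that we want.

\subsection{Closure of a self-embedding}\label{ss:closure}
Let $H$ be a handlebody and let $f\colon H\to H$ be an embedding with relatively compact image. Choose a compact codimension $0$ submanifold $C\subset H$ whose interior contains the closure of $f(H)$. The \emph{closure} of $f$ is the closed manifold
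\[ M_f=(C-\Int f(C))/(p\sim f(p),\ p\in\partial C). \]
It is the space of orbits of $f$ in $H-\bigcap_nf^n(H)$, so it does not depend on $C$. By isotopy extension, a family of self-embeddings gives a bundle of closures. There is a natural map from $M_f$ to the mapping torus of $f$, covered by a map of tangent microbundles. Hence $M_f$ is framed if $f$ is framed, and this construction commutes with the action of $G$. If $a\colon H'\to H$ and $b\colon H\to H'$ are framed embeddings and $b$ has relatively compact image, then $a$ induces an isomorphism $M_{ba}\cong M_{ab}$.

Let $\calN_1$ be the classifying space of framed pairs $(H,f)$, and let $\calN_2$ be that of framed diagrams $(H,H',a,b)$. Let $\calN$ be the homotopy coequalizer of the two maps $\calN_2\to\calN_1$ given by $ab$ and $ba$. Then the closure is a $G$-equivariant map from $\calN$ to the classifying space of closed framed manifolds.

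The $G$-space $\calN$ depends only on the $\infty$-category of framed handlebodies with its $G$-action. Indeed, relative compactness can be achieved by shrinking the source, so it does not affect the homotopy type. Moreover, the group of PL homeomorphisms of $H$ is equivalent to the space of self-embeddings of $H$ which are homotopy equivalences. It meets every component of the latter, by handle slides and twists. The fiber of the restriction to a compact core is the group of homeomorphisms of a half-open collar fixing its boundary, and this is contracted by pushing to infinity.

Put $C_0=S^1\times D^{d-1}$, with the product framing, and $\lambda(u,p)=(u,p/2)$. We describe handlebodies by their compactifications, and take $(C_0,\lambda)$ as the basepoint of $\calN$. Its closure is
\[ M_0=\partial C_0\times S^1_t=S^1_u\times S^{d-2}\times S^1_t, \]
where $t$ is the logarithm of the radius. The component of the basepoint is mapped to $\calB(M_0)$.

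Fix $k$, and put $B=(S^{d-3})^k$ and $m=\dim B$. We say that $\eta\in\pi_m(\calB(M_0))$ is a \emph{closure class} if its composition with the collapse $B\to S^m$ lifts, up to based homotopy, to a based map $B\to\calN$.

\begin{Lem}\label{lem:h}
Let $z\in\pi_j(G)$ with $j\geq2$ and $\rho(z)=0$. After replacing $z$ with a nonzero multiple, there is $h\in\pi_j(\tEmb(M_0,M_0),\mathrm{id})$ with twist $z$ such that $\langle h,\eta\rangle=0$ for every closure class $\eta$.
\end{Lem}
\begin{proof}
Let $\mathrm{Disk}_r$ be the full subcategory of framed manifolds which are unions of at most $r$ open disks. It is determined by the $r$-truncation of $E_d$, so $G$ acts on it through $A_r$. The functor $H\mapsto\fEmb(-,H)$ from framed handlebodies to presheaves on $\mathrm{Disk}_r$ is $G$-equivariant. On morphism spaces it is the $r$-th approximation of embedding calculus (\cite{BdBW1}). Since $d-1\geq3$, its connectivity tends to infinity with $r$, uniformly in the handlebodies (\cite{GK,GW}). The space $\calN$ can be formed in the essential image of this functor as well. Consequently, for large $r$, the action of $G$ on the Postnikov truncation of $\calN$ in degrees $\leq j+m+2$ factors through the identity component of $A_r$.

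Replace $z$ with a multiple which vanishes in $\pi_j(A_r)$, and fix a null-homotopy. This trivializes the action of $z$ on the truncation. At the basepoint it gives a trivialization of the family $M_0^{z(s)}$, $s\in S^j$, which is an element $h$ with twist $z$. If $\eta$ is a closure class, we apply the trivialization to a lift $B\to\calN$. By the equivariance of the closure, the map
\[ S^j\to\Map_*(S^m,\calB(M_0)),\qquad s\mapsto h(s)_*\eta, \]
becomes null-homotopic in $\Map_*(B,\calB(M_0))$.

Let $B'\subset B$ be the complement of the top cell. For any space $Q$, the connecting map $\Map_*(\Sigma B',Q)\to\Map_*(S^m,Q)$ is induced by the suspension of the attaching map, which is null-homotopic. So $\Map_*(S^m,Q)\to\Map_*(B,Q)$ is injective on homotopy groups at every basepoint. Hence $\langle h,\eta\rangle=0$.
\end{proof}

\subsection{Graph surgery as a closure}
Fix an open disk $\Delta\subset\partial C_0$. Put $U=\Delta\times S^1_t$, with its inclusion $i\colon U\to M_0$. For $n\geq0$, let $\mu_n\colon U\to U$ be a framed embedding of degree $n$ on $\pi_1$. Let $\iota\colon U\to\R^d$ be a framed embedding. These are unique up to isotopy.

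\begin{Lem}\label{lem:surgery}
For $\Gamma$ as in Theorem~\ref{thm:central}, there is $\xi\in\pi_m(\calB(U))$ such that
\begin{enumerate}
\item $Z_k(\iota_*\xi)=c[\Gamma]$ for a nonzero integer $c$, and
\item $(i\mu_n)_*\xi$ is a closure class for every $n\geq1$.
\end{enumerate}
\end{Lem}

We first recall the surgery of \cite[\S3]{Wa21}. Since $\Gamma$ has no bridge, Robbins' theorem gives a strongly connected orientation of its edges. There are $k$ vertices of type I, with one outgoing edge, and $k$ vertices of type II, with two outgoing edges. \emph{No directed cycle consists of type I vertices only}, because no edge could leave such a cycle.

To a vertex $v$ one associates a compact manifold $V_v\subset I^d$, which is a thickened Y-graph. It has a leaf $S^1$ for each incoming edge and a leaf $S^{d-2}$ for each outgoing edge. It is obtained from a manifold $V_v^+$ by drilling a tunnel along a trivial arc for each outgoing edge, where $V_v^+$ is a ball with a 1-handle for each incoming edge. The leaves $S^{d-2}$ are the meridians of the tunnels. An embedding of $\Gamma$ in a $d$-manifold determines a \emph{Y-link}, that is, an embedding of $\coprod_vV_v$ in which the two leaves of each edge form a Hopf link. We use the following facts.
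\begin{enumerate}
\item[(S1)] The surgery at $v$ re-embeds the tunnels in $V_v^+$, relative to their ends, and takes the complement. For type I there is one re-embedding. For type II there is a family over $S^{d-3}$, standard at the basepoint. Their derivatives are null-homotopic, so they lift to framed embeddings. (See \cite[\S3.7, 3.8, 5.3, 5.4]{Wa21}, where the $(d-2)$-dimensional components of the string links are kept standard.)
\item[(S2)] The surgery at $v$ becomes trivial once any one leaf is capped off (\cite[\S3.9]{Wa21}). Applying this successively along the connected graph $\Gamma$, we see that the surgery on a Y-link gives a trivial bundle if some vertex is omitted.
\item[(S3)] For a Y-link in $D^d$, the bundle over $B$ given by all the surgeries has $Z_k=\pm[\Gamma]$. This is the main theorem of \cite{Wa21}; by (S2), the other components of the base used there contribute zero.
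\end{enumerate}

\begin{proof}[Proof of Lemma~\ref{lem:surgery}]
\emph{Step 1: A self-embedding which contains a Y-link.}
Form $C$ by attaching to $C_0$, inside $\Delta$, a 1-handle $h_e$ for each edge $e$, and extend the framing. Let $J$ be the union of these handles and the part of the collar $C_0-\Int\lambda(C_0)$ over $\Delta$. Call $f\colon C\to\Int C$ \emph{local} if it equals $\lambda$ on $C_0$ and takes the handles into $J$. The closure of a local embedding is identified with $M_0$ outside a compact subset of $U$.

Choose disjoint framed embeddings of the $V_v^+$ in $\Int J$, such that the handle for an incoming edge $e$ runs once over $h_e$ and everything else lies in $\Int C_0$. Choose a local framed embedding $f_0$ with image in $\Int C_0$, such that $f_0(h_e)$ meets $\bigcup_vV_v^+$ exactly in the tunnel for $e$. Then the $V_v$ lie in $C-\Int f_0(C)$, and so they embed in $M_{f_0}$. As $f_0$ factors through $C_0$, we have $M_{f_0}\cong M_0$ relative to the complement of $U$.

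We claim that $\coprod_vV_v\subset U$ is a Y-link. Let $e$ be an edge from $v$ to $w$, and let $D_e$ be a cocore of $h_e$ which $f_0$ takes into the tunnel. The disk $f_0(D_e)$ is bounded by the leaf $S^{d-2}$ of $V_v$. Since $D_e$ misses $f_0(C)$, this disk lies in the fundamental domain $f_0(C-\Int f_0(C))$. There it meets $f_0(\coprod_u V_u)$ only in one cocore of the handle of $V_w$ for $e$. Thus each leaf $S^{d-2}$ is a small meridian of its partner circle. Its linking number is $+1$ for one of the two directions of $f_0(h_e)$ in the tunnel, and we use that one. The union of the $V_v$ and these disks has a handlebody as a neighborhood, so its position in $U$ is determined by its homotopy class. The leaves $S^1$ lie in a fundamental domain, and so they are null-homotopic in $U$. Their normal framings are the standard ones, as all embeddings are framed. This proves the claim.

Re-embedding the tunnels as in (S1) changes $f_0$ into a family of local framed embeddings $f_b$, $b\in B$. By construction, $M_{f_b}$ is the result of the surgery on this Y-link.

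\emph{Step 2: Joining the family to the basepoint.}
Let $*\in B$ be the basepoint. The handle $f_*(h_e)$ runs over $h_{e'}$ only if $e'$ enters a type I vertex which $e$ leaves. This relation among edges has no cycles. So $f_*(C)$ misses some handle, and $f_*$ factors through the manifold $C'$ obtained by deleting it. This factorization is a point of $\calN_2$. It joins $(C,f_*)$ to $(C',f_*|_{C'})$ in $\calN$. Repeating this, we reach $(C_0,\lambda)$. Along this path the closure is unchanged outside $U$. Hence the closures define a based map $\Xi\colon B\to\calB(U)$.

\emph{Step 3: Passing to a sphere.}
The space $\calB(U)$ is a connected, homotopy commutative H-space, by juxtaposition in $\Delta$. Therefore $\Xi$ is a sum of spherical classes $\xi_S$, one for each subproduct $S$ of $B$. By (S2), the classes $\xi_S$ with $S\neq B$ vanish in $B\Diff_c(U)$. They are torsion, since $\pi_l(\Map_c(U,SO_d))$ is finite for $l\geq d-3$. We precompose the family with a suitable self-map of nonzero degree on each factor of $B$, which kills them. Then $\Xi$ factors through a class $\xi\in\pi_m(\calB(U))$. Now (1) follows from (S3), and (2) holds for $n=1$.

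\emph{Step 4: Winding $n$ times.}
Choose disjoint small copies $\Delta_1,\ldots,\Delta_n$ of $\Delta$ inside $\Delta$. Let $\kappa$ be the end of an isotopy of $C_0$ which moves these disks by parallel translations and permutes them cyclically. Attach a copy of the handles to each $\Delta_l$ to obtain $C^{(n)}$, and extend $\kappa$ by permuting the copies. Consider the self-embedding of $C^{(n)}$ which is $\lambda$ on $C_0$, is $f_b$ on the first copy of the handles, and shrinks the other copies along a collar of the boundary. Let $f_b^{(n)}$ be its composition with $\kappa$.

The isotopy identifies the closure of $\kappa\lambda$ with $M_0$. In it, the disks $\Delta_l$ sweep out a single tube, which is a framed embedding of $U$ isotopic to $i\mu_n$. The closure of $f_b^{(n)}$ differs from $M_0$ only in this tube. There it consists of the fundamental domain of $f_b$ over $\Delta$, followed by $n-1$ product collars. So it is $(i\mu_n)_*\Xi(b)$.

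The relation of running over a handle again has no cycles for $f_*^{(n)}$. As in Step 2, we join $f_*^{(n)}$ to $\kappa\lambda$ by a path which changes the closure only in the tube, and then to $\lambda$ by the isotopy. The choice of a path in $\calB(U)$ does not affect $\xi$, as $\calB(U)$ is an H-space. This proves (2).
\end{proof}

\subsection{Unwinding the two circles}
Write $M_0=S^1_u\times Y$ with $Y=S^{d-2}\times S^1_t$, and let $\widetilde M=\R\times Y$ be the infinite cyclic cover.

\begin{Lem}\label{lem:cover}
Let $j\geq2d$. Let $\widetilde\theta\in\pi_j(\tEmb(U,\widetilde M))$ be a lift of $\theta\in\pi_j(\tEmb(U,M_0))$. If $\xi\in\pi_m(\calB(U))$ and $\langle\theta,\xi\rangle=0$, then $\langle\widetilde\theta,\xi\rangle$ is torsion.
\end{Lem}
\begin{proof}
The family $\xi$ is supported in a compact subset of $U$. After a translation, we may assume that all its images under $\widetilde\theta$ lie in $(0,\nu)\times Y$ for an integer $\nu$. So $\langle\widetilde\theta,\xi\rangle$ comes from a class $\zeta\in\pi_{j+m}(\calB((0,\nu)\times Y))$. Pull back the family $\langle\theta,\xi\rangle$ to the $\nu$-fold cover $(\R/\nu\Z)\times Y$. The result is obtained by inserting $\xi$ simultaneously along the $\nu$ lifts of $\theta$. The diagonal $S^m\to(S^m)^\nu$ deforms into the wedge, so this is the sum of the $\nu$ classes given by the single lifts. These are equal, because the deck transformations are isotopic to the identity. Hence $\nu\zeta$ vanishes in $\calB((\R/\nu\Z)\times Y)$.

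Forgetting framings is a rational isomorphism in this degree. So it remains to show that
\[ \pi_l(B\Diff(I\times Y,\partial))\to\pi_l(B\Diff(S^1\times Y)) \]
is injective for $l\geq2$. An element $K$ of the kernel is obtained by cutting $S^1\times Y$ along a family $\tau\in\pi_l(\Emb(Y,S^1\times Y))$. Lift $\tau$ to a family $\tau_0$ in $\R\times Y$, and let $\tau_1$ be the next lift. Then $K$ is the bundle of regions between $\tau_0$ and $\tau_1$. Let $K_s$ be the bundle of regions between $\tau_s$ and a fixed slice far to the right. Stacking induces the addition, so $K+K_1=K_0$. By translation, $K_1=K_0$. Thus $K=0$.
\end{proof}

\begin{Lem}\label{lem:poly}
Let $j\geq2$, let $\theta\in\pi_j(\tEmb(U,\R^d),\iota)$ and let $\xi\in\pi_m(\calB(U))$. For large $s$,
\[ \sum_{n=0}^s(-1)^n\binom sn\langle\theta\mu_n,\xi\rangle=0. \]
\end{Lem}
\begin{proof}
Let $H\subset\R^d$ be a standard handlebody with $s$ handles. Choose framed embeddings $a\colon U\to H$ and $b\colon H\to U$, where $a$ represents the product of the generators of $\pi_1(H)$, and $b$ sends each generator to the generator of $\pi_1(U)$. As $\iota b$ is isotopic to the inclusion, we may regard $\theta b$ as an element of $\Pi=\pi_j(\tEmb(H,\R^d),\mathrm{incl})$.

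Choose diffeomorphisms $\varphi_1,\ldots,\varphi_s$ of $\R^d$ with disjoint compact supports, such that $\varphi_l$ is the end of an isotopy which pushes the $l$-th handle into the 0-handle. The maps $f\mapsto\varphi_l^{-1}f\varphi_l$ define commuting endomorphisms $P_l$ of $\Pi$. They also give homotopy sections of the restriction maps $R_l$ which delete the $l$-th handle. These sections are compatible with the other restrictions. It follows that $\bigcap_l\ker R_l\subset\Pi$ is $\pi_j$ of the total homotopy fiber of the $s$-cube of restrictions. This group vanishes for large $s$, by multiple disjunction \cite{GK}; twists and framings do not change the total fiber.

Since $R_lP_l=R_l$, we obtain $\prod_l(1-P_l)(\theta b)=0$. We precompose this identity with $a$ and pair it with $\xi$. The term in which $n$ of the $P_l$ are absent is freely homotopic to $\theta\mu_n$, which gives the formula.
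\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:central}]
Take $\xi$ and $c$ from Lemma~\ref{lem:surgery}, and put $\alpha_\Gamma=c^{-1}\iota_*\xi$. Given $z$, replace it with a multiple and take $h$ from Lemma~\ref{lem:h}. By Lemma~\ref{lem:surgery}(2),
\[ \langle hi\mu_n,\xi\rangle=\langle h,(i\mu_n)_*\xi\rangle=0\qquad(n\geq1). \]

There is a framed embedding of $\widetilde M$ in $\R^d$. Indeed, the framing of $M_0$ is invariant under translations in $u$ and $t$. So the quarter turn of the $(u,t)$-torus is a framed automorphism of $M_0$, since its derivative is homotopic to the identity through rotations. It identifies $\widetilde M$ with the cover in the $t$-direction. That cover is $S^1\times(\R^{d-1}-\{0\})$, an open subset of a framed handlebody.

Lift $hi$ to $\widetilde M$ and compose with this embedding. We obtain $\theta\in\pi_j(\tEmb(U,\R^d))$ with twist $z$. By Lemma~\ref{lem:cover}, $\langle\theta\mu_n,\xi\rangle$ is torsion for all $n\geq1$. By Lemma~\ref{lem:poly}, so is $\langle\theta\mu_0,\xi\rangle$. We may take $\mu_0$ to be the composition of $\iota$ with a framed embedding $\R^d\to U$. The restriction of $\theta$ to this $\R^d$ is $z$, under $\tEmb(\R^d,\R^d)\simeq G$. Therefore, by Lemma~\ref{lem:samelson}, we have rationally
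\[ 0=\langle\theta\mu_0,\xi\rangle=\langle z,\iota_*\xi\rangle=\pm c\,[z,\alpha_\Gamma].\qedhere \]
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{\bf Kontsevich's characteristic class and the operad}\label{s:kon}

We prove Proposition~\ref{prop:kon}. Other homotopy invariance properties of Kontsevich's classes are proved in \cite{Ch,LX}.

We use the notation of \cite[\S2]{Wa21}. Let $\bC_n=\bC_n(S^d;\infty)$, and let $E\bC_n$ be the associated bundle for a framed $(D^d,\partial)$-bundle $E\to S^m$. The fiberwise boundary $\partial^vE\bC_n$ is a union of faces $E\bC_{n'}\times\bC^*_s(\R^d)$ with $n'<n$, on which some points collide or escape to infinity.

\begin{Lem}\label{lem:F}
Suppose that $z\in\pi_{m+d}(G)$ vanishes in $\pi_{m+d}(A_r)$, and let $E\to S^m$ be the corresponding framed bundle. Then there are smooth $\mathfrak S_n$-equivariant maps $F_n\colon E\bC_n\to\bC_n$, $n\leq r$, which restrict to $F_{n'}\times\mathrm{id}$ on each face.
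\end{Lem}
\begin{proof}
The clutching class of $E$ lies in $\pi_{m-1}$ of the space $\fEmb_c(\R^d,\R^d)\simeq\Omega^{d+1}G$ of framed embeddings which are standard outside a compact set. This space is the homotopy fiber of the derivative $PL_c(\R^d)\to\Map_c(\R^d,G)$. Boavida de Brito and Weiss \cite{BdBW2} identify its $r$-th embedding calculus approximation with the homotopy fiber of a map to $\Map_c(\R^d,A_r)$ from a space of self-maps of the truncated configuration category. They prove that the latter space is contractible. Homeomorphisms act on configuration categories, so the first fiber sequence maps to the second. Thus the map to the $r$-th approximation is $\Omega^{d+1}(G\to A_r)$; see also \cite{KK2}. By assumption it kills the clutching class. So the bundle over $S^m$ with fibers $T_r\fEmb_c(E_b,\R^d)$ has a section.

By Turchin \cite[\S6]{Tu}, this fiber is the space of derived maps from $\bC_\bullet(E_b)$ to $\bC_\bullet$, as $r$-truncated infinitesimal bimodules over the Fulton--MacPherson operad. We forget the operation of arity zero. The remaining structure maps are the inclusions of the faces. The space $E\bC_n$ is obtained from the union of its faces by attaching free $\mathfrak S_n$-cells, so the source is cofibrant. Hence the section is represented by strict maps $F_n$. We make them smooth by induction on $n$, using collars and relative approximation.
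\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:kon}]
Put $r=2k$ and $m=(d-3)k$. After replacing $z$ with a multiple, Lemma~\ref{lem:F} applies. Consider systems of closed $(d-1)$-forms $\omega_{ij}=\omega_{ji}$ on $E\bC_n$, $n\leq r$, compatible with permutations. Call such a system \emph{admissible} if the following holds on each face. If $i$ and $j$ both collide, or at least one of them escapes, then $\omega_{ij}$ is the pullback of the unit volume form by the direction map on $\bC_s^*(\R^d)$. Otherwise it is the pullback of the corresponding form on $E\bC_{n'}$. A symmetric propagator gives an admissible system. The formula for $Z_k$ makes sense for any admissible system, as a combination of integrals over $E\bC_{2k}$ of products of $3k$ forms.

Any two admissible systems are the ends of an admissible system on $I\times E$. We construct it by induction on $n$. The obstruction to extending $\omega_{ij}$ from the boundary of $I\times E\bC_n$ lies in $H^{d-1}(E\bC_n,\partial^vE\bC_n)$. This group vanishes, because
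\[ H^l(\bC_n,\partial\bC_n)\cong H_{dn-l}(C_n(\R^d))=0\qquad(l<d+n-1). \]
Averaging restores the symmetry. The Stokes argument of \cite[Appendix~E]{Wa21} uses only the restrictions of the forms to the faces, as prescribed above. So the two systems give the same value of $Z_k$.

Finally, the pullback of the standard system on $\bC_n$ by the maps $F_n$ is admissible. For this system, each integrand is pulled back from $\bC_{2k}$. It has degree $3k(d-1)>2kd=\dim\bC_{2k}$, so it vanishes.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
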